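\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\g}{\mathfrak g}
\newcommand{\p}{\mathfrak p}
\newcommand{\ft}{\mathfrak t}
\newcommand{\cA}{\mathcal A}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\theoremstyle{plain}
\newtheorem*{main}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title[The contribution of the trivial connection]{On the contribution of the trivial connection to quantum invariants of 3-manifolds}
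\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

Let $G$ be a compact, simply connected, simple Lie group of dimension $d$, with complexified Lie algebra $\g$. Witten's path integral \cite{Wi} predicts that, for large level $k$, the quantum $G$ invariant $\tau_k(M)$ of a closed oriented 3-manifold $M$ breaks up into contributions of the flat $G$ connections on $M$. Le, Murakami and Ohtsuki \cite{LMO} built from the Kontsevich invariant of links a series $\Omega(M)$ of trivalent graphs, now called the LMO invariant. They expected that substituting $\g$ into it would give the contribution of the trivial connection. In the present paper we prove this for every $G$ and every rational homology 3-sphere, that is, whenever the trivial connection is isolated.

The first task is to find this contribution inside the rigorous invariant of Reshetikhin and Turaev \cite{RT,Tu}. We put
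$$\kappa=k+h^\vee,\qquad h=2\pi i/\kappa,$$
where $h^\vee$ is the dual Coxeter number and long roots have square length $2$. A \emph{color} is a regular dominant weight $\lambda$; it stands for the representation $V_\lambda$ of highest weight $\lambda-\rho$. Let $M$ be obtained by surgery along a framed oriented link $L\subset S^3$ with $m$ components. Let $J_L(\lambda;h)$ be the quantum invariant of $L$ colored by $\lambda=(\lambda_1,\dots,\lambda_m)$, and let $d_\lambda$ be the product of the quantum dimensions. For a smooth class function $\chi$ on $G^m$ we put
\begin{align*}
F_k(L;\chi)&=\sum_\lambda\chi(e^{h\lambda_1},\dots,e^{h\lambda_m})\,d_\lambda\,J_L(\lambda;h),\\
\tau_k(L;\chi)&=F_k(U_+;1)^{-\sigma_+}F_k(U_-;1)^{-\sigma_-}F_k(L;\chi).
\end{align*}
The sum is over the colors of level $k$. Here $U_\pm$ is the unknot with framing $\pm1$, and $\sigma_\pm$ are the numbers of positive and negative eigenvalues of the linking matrix $\Lambda$ of $L$. Then $\tau_k(M)=\tau_k(L;1)$.

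Let $Y_L$ be the compact set of conjugacy classes of $G^m$ which occur as the holonomies of a flat connection on $M$ along the meridians of $L$. We call a sequence \emph{negligible} if it is $O(k^{-n})$ for every $n$.

\begin{main}
\leavevmode
\begin{enumerate}
\item If $\chi$ vanishes near $Y_L$, then $\tau_k(L;\chi)$ is negligible.
\item Let $M$ be a rational homology 3-sphere, and put $H=|H_1(M;\Z)|$. Then the identity is an isolated point of $Y_L$, and it comes only from the trivial connection. If $\chi=1$ near this point and $\chi=0$ near the rest of $Y_L$, then as $k\to\infty$
$$\tau_k(L;\chi)\ \sim\ H^{-d/2}\sum_{n\ge0}\Bigl(\frac hH\Bigr)^nW_\g\bigl(\Omega(M)^{(n)}\bigr).$$
Here $\Omega(M)^{(n)}$ is the part of degree $n$, and $W_\g$ is the substitution of $\g$.
\end{enumerate}
\end{main}

By (1), the Reshetikhin--Turaev sum concentrates at the flat connections. By (2), its piece at the trivial connection has a full asymptotic expansion, and this expansion is the LMO invariant. For an arbitrary closed $M$ we show that the part of the sum with small colors is an actual integral over a ball in $\mathbb R^{md}$, up to an exponentially small error. Its integrand is the Kontsevich invariant of $L$ (Theorem \ref{thm.integral}).

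Rozansky \cite{Ro} derived a surgery formula for the trivial connection contribution at the physical level of rigor. He used a formula, which he attributes to Reshetikhin, expressing $J_L$ as an integral over coadjoint orbits. The \AA rhus integral of Bar-Natan, Garoufalidis, Rozansky and Thurston \cite{Aarhus} is the formal diagrammatic version of this computation, and it equals the LMO invariant. We follow the same route, and our task is to control the errors. Kuriya, Le and Ohtsuki \cite{KLO} proved that $\Omega(M)$ recovers the perturbative invariants of \cite{Oh,Le}. Those are defined by congruences, and give no estimate of the complex numbers $\tau_k(M)$.

Analytic results have been obtained for special families: lens spaces and Seifert manifolds \cite{Je,LR,HT,Ma,AHLMSS}, and surgeries on the figure eight knot \cite{CM}. For $\g=sl_2$, Garoufalidis and L\^e \cite{GL2} found the asymptotics of the colored Jones polynomial of a knot for small colors. Part (1) is modeled on the study of the microsupport of $SU(2)$ knot states by Charles and March\'e \cite{CM}.

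The difficulty in (2) is that colors of size $\e k$ take part in the sum. For such colors single terms of the Kontsevich invariant are exponentially large in $k$, and they cancel. We overcome this by proving that the part of the logarithm of the Kontsevich invariant with $n$ legs and $l$ loops has size at most $C^{n+l}\,l!$. In particular each loop order converges in one fixed ball. Norms of this kind were used by Garoufalidis and L\^e \cite{GL1} to show that $\Omega(M)$ is a Gevrey series.

We isolate the contributions of the other flat connections, but we do not compute them. Nor do we decide whether $\Omega(M)$ distinguishes homology spheres, or detects $S^3$ \cite[Chapter 11]{Prob}.

In Section 1 we prove the estimate of the Kontsevich invariant. In Section 2 we replace its solid circles by coadjoint orbits. We prove (1) in Section 3, and (2) in Section 4. Section 5 contains some consequences. Constants denoted by $C$ or $c$ are positive. They may depend on the link and the group, and they may change from line to line.

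\section{The loop expansion of the Kontsevich invariant}

This section does not involve the group $G$. We write the Kontsevich invariant as an ordered exponential of trees, and we count the connected graphs which are made from these trees.

\subsection{Chord diagrams}

We use the conventions of \cite[Section 1]{LMO}. Let $\cA(\uparrow^m)$ be the space of chord diagrams on $m$ solid lines. Let $\cA(*_m)$ be the space of uni-trivalent graphs whose univalent vertices, called \emph{legs}, are labeled by $1,\dots,m$. Both are taken over $\C$, modulo the usual relations, and completed by degree. Components without legs are allowed. A connected graph with $n$ legs and first Betti number $l$ has degree $n+l-1$; we say that it has $l$ \emph{loops}.

The \emph{mass} of a linear sum $\sum c_DD$ of diagrams is $\sum|c_D|$. An element has mass at most $a$ if it can be written as such a sum.

\begin{defn}
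An element of $\cA(\uparrow^m)$ is \emph{tame} if it is an ordered exponential
$$\sum_{p\ge0}\int_{s_1>\dots>s_p}a(s_1)\cdots a(s_p)\,ds_1\cdots ds_p$$
over an interval, where $a(s)=\sum_Dc_D(s)D$ satisfies the following. The dashed graph of each $D$ is a tree, and for each $N\ge2$ the sum of $\int|c_D(s)|\,ds$ over the trees with $N$ legs is at most $C^N$.
\end{defn}

Products and inverses of tame elements are tame, as we see by concatenating or reversing intervals. Doubling a solid line preserves tameness, since it replaces a tree with $N$ legs by at most $2^N$ trees.

\subsection{The associator}

Let $t_{ij}$ be the chord joining the $i$-th and $j$-th lines. The Drinfeld associator is $\varphi(A,B)=G_1^{-1}G_0$, where $G_0$ and $G_1$ are the solutions of
$$G'(z)=\Bigl(\frac Az+\frac B{z-1}\Bigr)G(z)$$
with $G_0\sim z^A$ at $0$ and $G_1\sim(1-z)^B$ at $1$.

\begin{lem}\label{lem.tame}
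For $A=t_{12}/2\pi i$ and $B=t_{23}/2\pi i$, the element $\varphi(A,B)$ is tame.
\end{lem}

\begin{proof}
We have $G_0(z)=z^AE(A,B;z)$, where $E(A,B;z)$ is the ordered exponential over $0<s<z$ of
$$a(s)=\frac1{s-1}\sum_{n\ge0}\frac{(-\log s)^n}{n!}(\ad A)^nB .$$
In the same way $G_1(z)=(1-z)^BE(B,A;1-z)$. Hence
$$\varphi(A,B)=E(B,A;\tfrac12)^{-1}\,2^B\,2^{-A}\,E(A,B;\tfrac12).$$
Since $\int_0^1|\log s|^nds=n!$, it suffices by symmetry to write $(\ad t_{12})^nt_{23}$ as a sum of trees of mass at most $2^n$.

By a \emph{doubled leg} we mean the sum of a leg attached to the first line and the same leg attached to the second line. The chord $t_{12}$ commutes with a doubled leg. Let $D$ be a tree with one leg on the third line, one leg $e$ on the second line, and $n$ doubled legs, all at different heights. Only $e$ contributes to $[t_{12},D]$. By the STU relation the result is, up to sign, the tree in which $e$ has acquired a new branch ending on the first line.

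Now attach this branch to the second line instead, either just above or just below $e$. These two diagrams add up to zero by the AS relation. Adding half of their sum, we see that $[t_{12},D]$ is, up to sign, the average of two trees of the same kind with $n+1$ doubled legs. By induction $(\ad t_{12})^nt_{23}$ is a sum of mass at most $1$ of trees with $n$ doubled legs. Expanding the doubled legs completes the proof.
\end{proof}

\subsection{The connected part}

We fix a diagram $\mathcal D$ of $L$ with blackboard framing, whose $i$-th component has $s_i$ maximal points. The Kontsevich invariant $\hat Z(L)$ is the connected sum of an element $Z(\mathcal D)$ with $\nu^{s_i}$ along the $i$-th component, where $\nu$ is the invariant of the unknot \cite{LM,LMO}. The element $Z(\mathcal D)$ is obtained by stacking horizontal slabs. Up to reversal of orientations, each slab carries an element $\exp(\pm t_{ij}/2)$, or an associator or its inverse with a multiplied first line. All these are tame.

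We cut each solid circle of $Z(\mathcal D)$ at one point, and obtain a group-like element $T\in\cA(\uparrow^m)$. Let $\mu_{p,N}$ be the mass of the terms of $T$ which consist of $p$ trees having $N$ legs altogether. The trees are ordered by their parameters $s$, and so
\begin{equation}\label{eq.mass}
\sum_N\mu_{p,N}\,z^N\ \le\ \frac1{p!}\Bigl(\sum_{N\ge2}C^Nz^N\Bigr)^p
\end{equation}
holds coefficient by coefficient. In particular $\mu_{p,N}\le(2C)^N/p!$.

Let $\sym:\cA(*_m)\to\cA(\uparrow^m)$ be the symmetrization isomorphism. Put $\mathbf j=\exp\sum_{u\ge1}b_{2u}w_{2u}$, where $w_{2u}$ is the wheel with $2u$ legs and
$$\sum b_{2u}x^{2u}=\frac12\log\frac{\sinh(x/2)}{x/2}.$$
Let $\partial_{\mathbf j}$ be the operator which, for each label, glues all legs of $\mathbf j$ to some legs with that label. The diagrammatic Duflo map is $\Upsilon=\sym\circ\,\partial_{\mathbf j}$ \cite{Wheels}. It preserves the degree and the co-multiplication, so $\Upsilon^{-1}T$ is the exponential of its connected part.

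\begin{thm}\label{thm.loops}
We have $\Upsilon^{-1}T=\exp\sum_{n,l}Z_{n,l}$, where $Z_{n,l}$ is a linear sum of connected graphs with $n$ legs and $l$ loops whose mass is at most $C^{n+l}\,l!$.
\end{thm}

\begin{proof}
We recall the formula for $\sym^{-1}$. One divides the legs on each solid line into blocks in all possible ways. One then glues to a block of $b$ legs the multilinear part of the Campbell--Hausdorff series $\log(e^{y_1}\cdots e^{y_b})$, regarded as a sum of rooted trees. The roots become the new legs. By \cite{So} this multilinear part is a sum of $(b-1)!$ trees with coefficients of absolute value at most $1$. It is, up to orientation conventions, the element $T_{b+1}$ of \cite[Section 2]{LMO}.

The sum of $\prod(b-1)!$ over all divisions of $N$ objects into $n'$ blocks is the number of permutations with $n'$ cycles. It is at most the number $\binom{N-1}{n'-1}N!/n'!$ of divisions into $n'$ linearly ordered blocks, and so at most $2^NN!/n'!$.

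Next we apply $\partial_{\mathbf j}^{-1}=\partial_{\mathbf j^{-1}}$. The terms with $u$ legs in the product of $m$ copies of $\mathbf j^{-1}$ have mass at most $C^u$. They can be glued in at most $n'!/n!$ ways, where $n=n'-u$ is the number of remaining legs. Since $u\le N$, the terms of $\Upsilon^{-1}T$ with given $p,N,u,n$ have mass at most
$$\frac{(2C)^N}{p!}\cdot\frac{2^NN!}{n'!}\cdot\frac{C^un'!}{n!}\ \le\ C_1^N\frac{N!}{p!\,n!}.$$

Such a term is made of $p+n'$ trees and some wheels by $N+u$ gluings, so its Euler characteristic is $p+n-N$. If it is connected and has $l$ loops, then $N+1=p+n+l$. Hence
$$\frac{N!}{p!\,n!}\le\frac{(N+1)!}{p!\,n!\,l!}\,l!\le3^{N+1}\,l! .$$
Every tree has at least two legs, so $N\le2(N-p)=2(n+l-1)$. For given $n$ and $l$ there are therefore at most $4(n+l)^2$ choices of $(p,N,u)$. This gives the required bound.
\end{proof}

The term $Z_{2,0}$ is $\frac12\sum_{i,j}\Lambda_{ij}$ times the chord with labels $i$ and $j$.

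\section{Replacing solid circles by coadjoint orbits}

Our aim in this section is an approximation of $J_L(\lambda;h)$ which is uniform for $|h\lambda|\le\e$. Here $h$ may be any small complex number.

\subsection{Substituting the Lie algebra}

We put $\p=i\,\mathrm{Lie}(G)\subset\g$. The invariant form $(\ ,\ )$ is positive on $\p$, and we identify $\g$ with its dual. The weights lie in a Cartan subspace $\ft\subset\p$. On $\g^m$ we use the Hermitian norm $|z|$, and real and imaginary parts with respect to $\p^m$. We put
\begin{gather*}
\Lambda(x,x)=\sum_{i,j}\Lambda_{ij}(x_i,x_j),\qquad j(y)=\det{}^{1/2}\frac{\sinh(\ad y/2)}{\ad y/2},\\
\langle f\rangle(x)=\int_{G^m}f(\Ad_{g_1}x_1,\dots,\Ad_{g_m}x_m)\,dg .
\end{gather*}
Let $D(\lambda)$ be the polynomial $\prod_i\dim V_{\lambda_i}$. Then $d_\lambda=D(\lambda)\prod_ij(h\lambda_i)/j(h\rho)$.

We denote by $\hat W_\g$ the substitution of $\g$ in which a diagram of degree $n$ is multiplied by $h^n$. We use two known facts.
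\begin{enumerate}
\item[(a)] The Taylor series of the entire function $J_L(\lambda;h)$ of $h$ is obtained from $\hat W_\g(\hat Z(L))$ by taking the trace in $V_{\lambda_i}$ along the $i$-th circle \cite{LM}. In particular $\nu$ acts on $V_{\lambda_i}$ as the scalar $j(h\lambda_i)/j(h\rho)$.
\item[(b)] Under $\hat W_\g$ the map $\Upsilon$ becomes the Duflo map $\sym\circ\,j(\partial)$ in each variable \cite{Wheels}. By Kirillov's character formula, the trace of $\Upsilon f$ in $\bigotimes V_{\lambda_i}$ is $D(\lambda)\langle f\rangle(\lambda)$ for each polynomial $f$ on $\g^m$.
\end{enumerate}
They give an equality of formal power series in $h$,
\begin{equation}\label{eq.formal}
J_L(\lambda;h)=D(\lambda)\langle Q\rangle(\lambda),\qquad
Q(x;h)=\hat W_\g(\Upsilon^{-1}T)\prod_i\Bigl(\frac{j(hx_i)}{j(h\rho)}\Bigr)^{s_i}.
\end{equation}

A connected graph with $n$ legs and $l$ loops has at most $3(n+l)$ edges. Its value under $W_\g$ is thus a homogeneous polynomial of degree $n$ bounded by $C^{n+l}|x|^n$. By Theorem \ref{thm.loops} we have
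$$Q(x;h)=\exp\sum_{l\ge0}h^{l-1}S_l(hx),$$
where all the $S_l$ are holomorphic on one ball about $0$ in $\g^m$. On this ball
\begin{equation}\label{eq.gevrey}
|S_l(y)|\le C_0^{l+1}\,l!,\qquad S_0(y)=\tfrac12\Lambda(y,y)+O(|y|^3),
\end{equation}
for a fixed constant $C_0$. We define the function
$$Q^{[N]}(x;h)=\exp\sum_{l=0}^Nh^{l-1}S_l(hx).$$

\subsection{The orbit formula}

\begin{thm}\label{thm.orbit}
There are $\e_1,c>0$ such that, for all small $h\in\C\setminus\{0\}$ and all colors with $|h\lambda|\le\e_1$,
$$\bigl|D(\lambda)^{-1}J_L(\lambda;h)-\langle Q^{[N]}(\,\cdot\,;h)\rangle(\lambda)\bigr|\le Ce^{-c/|h|},
\qquad N=\Bigl\lfloor\frac1{4C_0|h|}\Bigr\rfloor .$$
\end{thm}

\begin{proof}
We fix $h$, $N$ and $\lambda$. On the disk $|z|\le2|h|$ we consider the holomorphic function
$$R(z)=D(\lambda)^{-1}J_L(\lambda;z)-\langle Q^{[N]}(\,\cdot\,;z)\rangle(\lambda).$$
The terms omitted from $Q^{[N]}$ are divisible by $z^N$. Hence $R$ vanishes to order $N$ at $0$ by \eqref{eq.formal}. We bound the two terms of $R$ separately.

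For $|x|=|\lambda|$ we have $|z^{-1}S_0(zx)|\le C\e_1^2/|h|$. Since $l!\le N^{l-1}$ for $1\le l\le N$, we also have
$$\sum_{l=1}^N|z|^{l-1}|S_l(zx)|\le C_0^2\sum_{l\ge1}(2|h|C_0N)^{l-1}\le2C_0^2 .$$
So the second term of $R$ is at most $C\exp(C\e_1^2/|h|)$.

A unit vector of $\p$ acts on $V_{\lambda_i}$ with norm at most $|\lambda|$. A diagram consisting of $p$ trees with $N'$ legs has degree $N'-p$, and it acts on $\bigotimes V_{\lambda_i}$ with norm at most $(C|\lambda|)^{N'}$. By \eqref{eq.mass} the series obtained from $T$ converges absolutely on the disk, with norm at most
$$\exp\Bigl(|z|^{-1}\sum_{N'\ge2}(C|z\lambda|)^{N'}\Bigr)\le\exp(C\e_1^2/|h|).$$
The factors $j(z\lambda_i)/j(z\rho)$ are bounded, because $|\rho|\le|\lambda|$. So the first term of $R$ satisfies the same bound as the second.

The Schwarz lemma now gives $|R(h)|\le2^{-N}C\exp(C\e_1^2/|h|)$. The constants here stay fixed when $\e_1$ decreases, so a small $\e_1$ gives the theorem.
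\end{proof}

\section{Localization at flat connections}

In this section $M$ is any closed oriented 3-manifold, and $h=2\pi i/\kappa$. We prove part (1) of the Main Theorem for an arbitrary link in $M$ in place of the meridians. The extra generality shows that the contributions are topological invariants.

\subsection{Links colored by smooth functions}

Let $\mathcal C_k$ be the modular category of $G$ at level $k$. Its fusion algebra is the algebra of functions on the set of colors of level $k$, with $V$ corresponding to $\lambda\mapsto\tr_V(e^{h\lambda})$ \cite[Chapter 3]{BK}. A smooth class function $\chi$ on $G^m$ therefore gives a coloring of any framed oriented link $K\subset M$ with $m$ components. We denote the resulting invariant by $\tau_k(M,K;\chi)$.

A meridian colored by $V$ multiplies a strand of color $\lambda$ by $\tr_V(e^{h\lambda})$. So $\tau_k(M,K;\chi)=\tau_k(L;\chi)$ when $K$ consists of the meridians of $L$. Let $Y_K$ be the image of $\Hom(\pi_1M,G)$ in the set of conjugacy classes of $G^m$ under the holonomy along $K$.

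We choose a Heegaard surface $\Sigma$ which contains $K$ and induces its framing. The category $\mathcal C_k$ is unitary \cite{We}. So the TQFT assigns Hilbert spaces to surfaces with marked points, and reflected cobordisms give adjoint maps \cite[Chapter IV]{Tu}. On the space of $\Sigma$ the two handlebodies give, after normalization, unit vectors $v$ and $w$. We have
\begin{equation}\label{eq.pairing}
\tau_k(M,K;\chi)=c_k\,\langle w,T_\chi v\rangle .
\end{equation}
Here $|c_k|$ is a fixed power of $|F_k(U_+;1)|$, which grows polynomially in $k$. The map $\chi\mapsto T_\chi$ is a $*$-homomorphism to the operators of the curves $K$. In particular $|\tau_k(M,K;\chi)|\le Ck^C\sup|\chi|$.

\subsection{Link operators}

A framed link in $\Sigma\times[0,1]$, colored by fixed representations of $G$, gives an operator on the space of $\Sigma$ for every large $k$. By a \emph{link operator} we mean a finite linear sum of these, with coefficients which converge as $k\to\infty$. Its \emph{symbol} is the corresponding function on $\Hom(\pi_1\Sigma,G)$, in which each component is replaced by the trace of its holonomy. For $SU(n)$, results close to the next lemma are in \cite{An,MN}.

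\begin{lem}\label{lem.operators}
Let $A$ and $B$ be link operators.
\begin{enumerate}
\item We have $\|(\ad A)^nB\|=O(k^{-n})$ for each $n\ge0$.
\item If $A$ is self-adjoint and its symbol is at least $a$, then $A\ge a-o(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
The operator of a ribbon graph in general position is a composite of two kinds of maps between spaces of $\Sigma$ with marked points. Those given by braids are unitary. Those given by a local morphism $f$ of $\mathcal C_k$ have norm at most $\|f\|$, because the space of a marked surface is a $*$-functor of the color. Cups and caps with fixed colors are bounded, so link operators are bounded.

The difference between a positive and a negative crossing of fixed colors has norm $O(1/k)$, since the double braiding is unitary with eigenvalues $1+O(1/k)$. A commutator with a link is a finite sum of such differences. Thus $(\ad A)^nB$ is a finite sum of operators of singular links with $n$ double points. This proves (1).

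For (2) we take limits along an arbitrary free ultrafilter on the levels. Consider the category whose objects are the representations of $G$, and whose morphisms are bounded sequences of morphisms of $\mathcal C_k$, modulo those tending to zero. It is a symmetric $C^*$-tensor category with conjugates and trivial twist, and it has the fusion rules of $G$. By \cite{DR} it is the category of representations of a compact group. That group has a faithful representation. It is connected, since no finite set of irreducible representations other than $\{1\}$ is closed under fusion. A connected reductive group is determined by its fusion rules \cite{KLV}, so the limit category is $\mathrm{Rep}\,G$.

Consequently ribbon graphs colored by $\mathrm{Rep}\,G$ define elements of the ultraproduct of the operator algebras. These elements respect the local relations of $\mathrm{Rep}\,G$, and are unchanged by crossing changes. They generate a commutative $C^*$-algebra.

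Let $g$ be the genus of $\Sigma$. Pushing graphs into a bouquet of $2g$ circles and using the Peter--Weyl theorem, we see that the span of these elements is a quotient of $\C[G_\C^{2g}]^{G_\C}$. Sliding a strand over the 2-cell of $\Sigma$ kills the invariant part of the ideal of the surface relation. Hence each character of the $C^*$-algebra is evaluation at a semisimple representation $\alpha:\pi_1\Sigma\to G_\C$.

Every element of $\pi_1\Sigma$ is represented by a knot consisting of a cup, a braid and a cap. Its operator with color $V$ has norm at most $\dim_qV$. So all traces of $\alpha$ in a faithful representation $V$ are bounded by $\dim V$. The trace form is nondegenerate on the semisimple algebra spanned by the image of $\alpha$, so this image is bounded. Thus $\alpha$ is conjugate into $G$.

It follows that the spectrum of the limit of $A$ consists of values of its symbol. This spectrum contains the limit of the lowest eigenvalue of $A$, which proves (2).
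\end{proof}

If $B_1,\dots,B_s$ are commuting self-adjoint link operators and $f\in C_c^\infty(\mathbb R^s)$, then also
\begin{equation}\label{eq.smooth}
\|(\ad A)^nf(B_1,\dots,B_s)\|=O(k^{-n}).
\end{equation}
Indeed, Duhamel's formula and (1) give $\|(\ad A)^ne^{i\xi\cdot B}\|\le C_nk^{-n}(1+|\xi|)^n$, and we integrate against the Fourier transform of $f$. By Schwarz's theorem \cite{Sch}, a smooth class function is a smooth function of the real and imaginary parts of the fundamental characters. So \eqref{eq.smooth} applies to $T_\chi$.

\subsection{The localization theorem}

\begin{thm}\label{thm.local}
If $\supp\chi$ is disjoint from $Y_K$, then $\tau_k(M,K;\chi)$ is negligible. This holds uniformly when $\chi$ runs over a set which is bounded in $C^\infty$ and has supports in a fixed compact set disjoint from $Y_K$.
\end{thm}

\begin{proof}
We choose a faithful self-dual representation $V$, and complete systems of meridian disks of the two handlebodies. Let $H_1$ be the sum of $\dim_qV-T_{\beta,V}$ over the boundaries $\beta$ of the disks of the first system, where $T_{\beta,V}$ is the operator of $\beta$ colored by $V$. Define $H_2$ in the same way from the second system. These operators are self-adjoint, and $H_1v=H_2w=0$. Their symbols are non-negative, and the common zero set of the symbols is $\Hom(\pi_1M,G)$.

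By the Weierstrass theorem there is a real polynomial $p$ in the characters of $G^m$ with $p\le0$ on $\supp\chi$ and $p\ge5$ on $Y_K$. Put $H_3=T_p$. We multiply $H_1$ and $H_2$ by a large constant. By compactness the symbol of $H_1+H_2+H_3$ is then at least $9/2$. By Lemma \ref{lem.operators}(2), for large $k$,
\begin{equation}\label{eq.four}
H_1+H_2+H_3\ge4 .
\end{equation}

Take $f\in C_c^\infty(-1,1)$ with $f(0)=1$, and put $u=f(H_2)T_\chi v$. Then $\langle w,u\rangle=\langle w,T_\chi v\rangle$. Let $\Pi_i$ be the spectral projection of $H_i$ for $(1,\infty)$. We claim that each $\Pi_iu$ is negligible.

We have $\Pi_2u=0$. Since $H_1v=0$, we have $H_1^nu=(\ad H_1)^n(f(H_2)T_\chi)\,v$. This is $O(k^{-n})$ by \eqref{eq.smooth}, which settles $\Pi_1u$.

Let $\Pi'$ be the spectral projection of $H_3$ for $(-\infty,0]$, so that $T_\chi=\Pi'T_\chi$. An operator of the form $X=\Pi_3X\Pi'$ satisfies
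$$X=\int_0^\infty e^{-sH_3}[H_3,X]\,e^{sH_3}\,ds,$$
and hence $\|X\|\le\|[H_3,X]\|$. Iterating, we get $\|\Pi_3f(H_2)\Pi'\|\le\|(\ad H_3)^nf(H_2)\|=O(k^{-n})$. This proves the claim.

The $H_i$ are bounded. So the claim and \eqref{eq.four} give $4\|u\|^2\le3\|u\|^2$ up to a negligible term. Thus $u$ is negligible, and so is $\tau_k(M,K;\chi)$ by \eqref{eq.pairing}. The uniformity follows from the Banach--Steinhaus theorem, applied to the functionals $\chi\mapsto k^n\tau_k(M,K;\chi)$.
\end{proof}

\subsection{Contributions of flat connections}

Let $X$ be a union of connected components of $\Hom(\pi_1M,G)$. We say that $(K,\chi)$ \emph{selects} $X$ if $\chi=1$ near the image of $X$ in $Y_K$, and $\chi=0$ near the image of its complement.

\begin{prop}\label{prop.invariance}
Up to a negligible sequence, $\tau_k(M,K;\chi)$ is the same for all pairs $(K,\chi)$ which select $X$.
\end{prop}

\begin{proof}
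Given two such pairs, we make $K$ and $K'$ disjoint. The function $\chi\otimes1-1\otimes\chi'$ vanishes near $Y_{K\cup K'}$, and a component colored by $1$ can be erased. So Theorem \ref{thm.local} applies to the difference.
\end{proof}

\begin{defn}
We denote this sequence by $\tau_k^X(M)$, and call it the \emph{contribution} of $X$.
\end{defn}

For $G=SU(n)$ the traces of finitely many elements of $\pi_1M$ separate the conjugacy classes of representations. Every component can then be selected, and $\tau_k(M)$ is the sum of the contributions of the components, up to a negligible sequence.

Let $G$ be arbitrary, and let $M$ be a rational homology 3-sphere. The Zariski tangent space of $\Hom(\pi_1M,G)$ at the trivial representation is $\Hom(\pi_1M,\mathrm{Lie}(G))=0$. So this representation is isolated, and the remaining ones form a compact set. The meridians of $L$ normally generate $\pi_1M$, so none of the remaining ones maps to the identity in $Y_L$. Hence the identity is isolated in $Y_L$. The sequence in part (2) of the Main Theorem is therefore the contribution of the trivial connection. We denote it by $\tau_k^0(M)$.

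\section{The contribution of the trivial connection}

We first replace the sum over small colors by an integral, for an arbitrary framed link. We then evaluate the integral when $\Lambda$ is invertible.

\subsection{Replacing the sum by an integral}

With $h=2\pi i/\kappa$ and $N$ as in Theorem \ref{thm.orbit}, we put
$$\Phi_k(z)=Q^{[N]}(\kappa z;h)\prod_i\frac{j(2\pi iz_i)}{j(h\rho)}$$
on a small ball about $0$ in $\g^m$. By \eqref{eq.gevrey},
\begin{equation}\label{eq.wkb}
\Phi_k(z)=e^{\kappa s(z)}a_k(z),\qquad s(z)=\pi i\Lambda(z,z)+O(|z|^3).
\end{equation}
Here $s$ and $a_k$ are holomorphic, and $a_k$ has a uniform asymptotic expansion in non-negative powers of $1/\kappa$. We fix $B$ such that $|\Phi_k(z)|\le Ce^{B\kappa|z|^2}$. For $2\pi|\lambda|\le\e_1\kappa$, Theorem \ref{thm.orbit} gives
\begin{equation}\label{eq.summand}
d_\lambda J_L(\lambda;h)=D(\lambda)^2\langle\Phi_k\rangle(\lambda/\kappa)+O(e^{-c\kappa}).
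\end{equation}

The phase $s$ need not be purely imaginary on $\p^m$, so we use holomorphic weights. Put $A=32B+4$. Let $\chi$ be a bounded $G^m$-invariant function on $\p^m$, supported in $|y|\le\e$. Its \emph{smoothing} is the invariant entire function
$$\psi(z)=\Bigl(\frac{A\kappa}\pi\Bigr)^{md/2}\int_{\p^m}\chi(y)\,e^{-A\kappa(z-y,\,z-y)}dy .$$

\begin{thm}\label{thm.integral}
Let $L$ be any framed link. If $\e$ is small enough, then
$$\sum_{|\lambda|\le2\e\kappa}\psi(\lambda/\kappa)\,d_\lambda J_L(\lambda;h)
=(c_G\kappa^d)^m\int_{y\in\p^m,\ |y|\le2\e}\psi(y)\Phi_k(y)\,dy+O(e^{-c\kappa}\sup|\chi|),$$
where $c_G>0$ depends only on $G$.
\end{thm}

\begin{proof}
We may assume $\sup|\chi|=1$. The tail estimate for a Gaussian gives
\begin{equation}\label{eq.psi}
|\psi(z)|\le C\exp A\kappa\Bigl(|\im z|^2-\tfrac12\operatorname{dist}(\re z,\supp\chi)^2\Bigr).
\end{equation}
We fix $\eta>0$ with $9A\eta^2\le1$. Using $|\Phi_k|\le Ce^{16B\kappa\e^2}$ on $|z|\le4\e$, we obtain
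\begin{equation}\label{eq.edge}
|\psi(z)\Phi_k(z)|\le Ce^{-\kappa\e^2}\qquad\text{if }2\e\le|\re z|\le3\e\text{ and }|\im z|\le3\eta\e .
\end{equation}

Let $\vartheta$ be a smooth radial function, equal to $1$ on $|y|\le2\e$ and supported in $|y|<3\e$. On the complexification of $\ft^m$ we put
$$g(y)=\psi(y)\,D(\kappa y)^2\,\langle\Phi_k\rangle(y).$$
This function is invariant under the Weyl group $W^m$, and it vanishes on the walls. Let $P$ be the weight lattice. By \eqref{eq.summand} and \eqref{eq.edge}, the left hand side of the theorem is $|W|^{-m}\sum\vartheta g$ over $\kappa^{-1}P^m$, up to an exponentially small term.

We apply the Poisson summation formula. By Weyl's integration formula on $\p$, the zero Fourier coefficient gives the required integral, again up to \eqref{eq.edge}. The other coefficients are indexed by the vectors $\beta\ne0$ of the $m$-th power of the coroot lattice. Up to a common power of $\kappa$ and a constant, they are
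$$|\beta|^{-2r}\int_{\ft^m}\Delta^r(\vartheta g)(y)\,e^{-2\pi i\kappa(\beta,y)}dy,$$
where we fix $r$ so that $\sum|\beta|^{-2r}$ converges. By Cauchy's estimate on disks of radius $1/\kappa$, the derivatives of $g$ obey the same exponential bounds as $\psi\Phi_k$, up to powers of $\kappa$.

The region $|y|\ge2\e$ is exponentially small by \eqref{eq.edge}. We translate the ball $|y|\le2\e$ by $-i\eta\e\beta/|\beta|$. The part swept out by its boundary is exponentially small by \eqref{eq.edge}. On the translated ball the integrand is at most a power of $\kappa$ times
$$\exp\kappa\bigl((16B+1)\e^2-2\pi\eta\e|\beta|\bigr).$$
Since $|\beta|\ge1$, this is exponentially small for small $\e$, uniformly in $\beta$. Summing over $\beta$ completes the proof.
\end{proof}

From now on we identify invariant functions supported near $0\in\p^m$ with class functions on $G^m$, by $y\mapsto e^{2\pi iy}$.

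\begin{rem}
Let $\chi$ be smooth. The smoothing of $\sum_{u<n}(-\Delta/4A\kappa)^u\chi/u!$ is $\chi+O(\kappa^{-n})$. By the bound following \eqref{eq.pairing}, Theorem \ref{thm.integral} thus computes $\tau_k(L;\chi)$ to any order. No condition on the homology of $M$ is needed for this.
\end{rem}

\subsection{Formal Gaussian integration}

We assume that $\Lambda$ is invertible. We give $h$ the weight $2$ and $x$ the weight $-1$. A \emph{perturbed Gaussian} is a series
$$\mathcal F=\sum_{v\ge0}P_v(x;h)\,e^{h\Lambda(x,x)/2},$$
where $P_v$ is a polynomial of weight $v$. Its formal Gaussian integral is
$$I(\mathcal F)=\sum_{v\ge0}\exp\Bigl(-\frac1{2h}\Lambda^{-1}(\partial,\partial)\Bigr)P_v\Big|_{x=0}\ \in\C[[h]].$$
The weight of $\hat W_\g$ of a graph is its number of trivalent vertices. So the series
$$\check Q(x;h)=Q(x;h)\prod_ij(hx_i)/j(h\rho)$$
is a perturbed Gaussian.

Let $\check T\in\cA(\uparrow^m)$ be $T$ multiplied by $\nu^{s_i+1}$ on the $i$-th line. It closes up to the element $\check Z(L)$ of \cite{LMO}. We put $I(L)=I(\hat W_\g\sym^{-1}\check T)$. This is the substitution of $\g$ into the unnormalized \AA rhus integral of $L$. The equality of the \AA rhus integral with the LMO invariant (\cite[Part III]{Aarhus}; see also \cite[Section 1.1]{BL}) gives
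\begin{equation}\label{eq.aarhus}
I(U_+)^{-\sigma_+}I(U_-)^{-\sigma_-}I(L)=\sum_{n\ge0}\Bigl(\frac hH\Bigr)^nW_\g\bigl(\Omega(M)^{(n)}\bigr).
\end{equation}
The following lemma is a form of the wheeled \AA rhus formula of Bar-Natan and Lawrence \cite{BL}, and the proof follows their idea.

\begin{lem}\label{lem.wheeled}
We have $I(L)=I(\check Q)$.
\end{lem}

\begin{proof}
The formal integral of a derivative is zero, and $j(\partial)-1$ is a series of derivatives of increasing weight. Hence $I(L)=I(\hat W_\g\Upsilon^{-1}\check T)$. By (a) and (b) of Section 2, the series $\hat W_\g\Upsilon^{-1}\check T$ and $\check Q$ have the same average over $G^m$ at every color. Their coefficients are polynomials, so the averages are equal.

It remains to show that $\langle\mathcal F\rangle=0$ implies $I(\mathcal F)=0$. Averaging preserves the weight. So we may assume that $\mathcal F$ has a single term $P_v$, and we may put $h=i$. For $t>0$ the convergent integral of $\mathcal Fe^{-t|x|^2/2}$ over $\p^m$ vanishes. It is a non-zero multiple of the formal integral of $P_v$ with respect to the matrix $\Lambda+it$. Letting $t\to0$ proves the lemma.
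\end{proof}

\subsection{Stationary phase}

\begin{prop}\label{prop.phase}
Suppose that $\Lambda$ is invertible. Let $\chi$ be equal to $1$ near the identity and to $0$ near the rest of $Y_L$. Then
$$F_k(L;\chi)\ \sim\ (c_G\kappa^{d/2})^m\,|\det\Lambda|^{-d/2}\,e^{\pi id(\sigma_+-\sigma_-)/4}\,I(L).$$
\end{prop}

\begin{proof}
Let $a>0$ be the least absolute value of an eigenvalue of $\Lambda$. We choose $\eta$ with $9A\eta^2\le1$ and $A\eta\le a$. We then choose $\e$ so small that Theorem \ref{thm.integral} holds, that $Y_L$ meets $|y|\le3\e$ only at $0$, and that $|s(z)-\pi i\Lambda(z,z)|\le\frac12\eta a|z|^2$ for $|z|\le4\e$.

The numbers $|F_k(U_\pm;1)|$ grow polynomially, so Theorem \ref{thm.local} applies to $F_k$ as well as to $\tau_k$. We may therefore assume that $\chi$ is supported in $|y|\le\e$, and that $\chi=1$ on some ball $|y|\le r$.

Let $\psi$ be the smoothing of $\chi$, and let $\vartheta$ be as above. The functions $\vartheta\psi-\chi$ are bounded in $C^\infty$ as $k$ varies, and they are exponentially small on $|y|\le r/2$. We cut them into a part supported in that ball and a part supported in a fixed annulus. The first part contributes a negligible sequence by \eqref{eq.pairing}. So does the second, by the uniformity in Theorem \ref{thm.local}. By Theorem \ref{thm.integral} and \eqref{eq.edge} we obtain, up to a negligible sequence,
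$$F_k(L;\chi)=(c_G\kappa^d)^m\int_{|y|\le2\e}\psi\,\Phi_k\,dy .$$

Let $E$ be the orthogonal involution of $\p^m$ given by the sign of the symmetric matrix $\Lambda$. We deform the ball by $z=y+itEy$ for $0\le t\le\eta$. The part swept out by the boundary is exponentially small by \eqref{eq.edge}. At $t=\eta$ we have
$$\re\bigl(\pi i\Lambda(z,z)\bigr)\le-2\pi\eta a|y|^2,\qquad |z|^2\le2|y|^2,\qquad|\im z|=\eta|y| .$$
Hence $|\Phi_k(z)|\le Ce^{-5\eta a\kappa|y|^2}$, while $|\psi(z)|\le Ce^{\eta a\kappa|y|^2}$ by \eqref{eq.psi}. So the region $|y|\ge r/2$ is exponentially small. On $|y|\le r/2$ the estimate \eqref{eq.psi} for $1-\chi$ shows that we may replace $\psi$ by $1$, with an exponentially small error.

We are left with the integral of $e^{\kappa s}a_k$ over a ball on which $\re s\le-5\eta a|y|^2$. By Laplace's method it has an asymptotic expansion, obtained by integrating the Taylor series term by term against the Gaussian $e^{\pi i\kappa\Lambda(z,z)}$. The integral of this Gaussian is
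$$\kappa^{-md/2}\,|\det\Lambda|^{-d/2}\,e^{\pi id(\sigma_+-\sigma_-)/4}.$$
In the variable $x=\kappa z$ the Gaussian is $e^{h\Lambda(x,x)/2}$, and the expanded integrand is $\check Q$. So the remaining factor is $I(\check Q)$, which is $I(L)$ by Lemma \ref{lem.wheeled}.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Part (1) is Theorem \ref{thm.local} for the meridians of $L$. The first assertion of (2) was shown at the end of Section 3.

Surgery along $U_\pm$ gives $S^3$, so $Y_{U_\pm}$ is a single point. Hence Proposition \ref{prop.phase} applies to $U_\pm$ with $\chi=1$, and gives
$$F_k(U_\pm;1)\sim c_G\kappa^{d/2}e^{\pm\pi id/4}I(U_\pm).$$
We have $m=\sigma_++\sigma_-$ and $|\det\Lambda|=H$. In the quotient which defines $\tau_k(L;\chi)$, the powers of $c_G\kappa^{d/2}$ and the roots of unity cancel. By \eqref{eq.aarhus} what remains is the required formula.
\end{proof}

\section{Properties of the contribution of the trivial connection}

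\subsection{Comparison with the arithmetic expansion}

Let $\tau^\g(M)$ be the perturbative invariant of \cite{Oh,Le}, written with our normalization of the invariant form. It is defined by congruences for quantum invariants at roots of unity of prime order. The next proposition says that this arithmetic expansion is also an analytic one.

\begin{prop}
Let $M$ be a rational homology 3-sphere.
\begin{enumerate}
\item We have $\tau_k^0(M)\sim H^{-\operatorname{rank}(G)/2}\,\tau^\g(M)$.
\item If $\tau_k(M)$ is not asymptotic to this series, then $\pi_1M$ has a non-trivial representation in $G$.
\item If $H=1$ and $G=SU(2)$, then the asymptotic expansion of $\tau_k^0(M)$ determines $\tau_k(M)$ for every $k$.
\end{enumerate}
\end{prop}

\begin{proof}
By \cite[Theorem 1.1]{KLO} the series \eqref{eq.aarhus} equals $H^{(d-\operatorname{rank}G)/2}\tau^\g(M)$. This gives (1). If there is no non-trivial representation, then $\chi=1$ selects the trivial connection, which gives (2). By Habiro \cite{Ha}, the series $\tau^{sl_2}(M)$ of an integral homology sphere determines its quantum $SU(2)$ invariants at all roots of unity. This gives (3).
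\end{proof}

\subsection{The first term}

We write $\Omega(M)^{(1)}=H\,c(M)\,\theta$, where $\theta$ is the theta graph. The number $c(M)$ is a universal multiple of the Casson--Walker invariant \cite{LMO}. Since $W_\g(\theta)=2h^\vee d$, the Main Theorem gives the following.

\begin{prop}
For each rational homology 3-sphere,
$$\tau_k^0(M)=H^{-d/2}\Bigl(1+\frac{4\pi i\,h^\vee d}{\kappa}\,c(M)+O(k^{-2})\Bigr).$$
\end{prop}

In particular the first correction for $SU(n)$ is $n(n^2-1)/6$ times the one for $SU(2)$. This is the ratio proposed in the final remark of the preprint version of \cite{LMO}.

\subsection{Knots}

\begin{rem}
Let $K\subset S^3$ be a knot with framing $0$. The functions $S_l$ are then $G$-invariant, and $S_0=0$ by the AS relation. For $|h\lambda|\le\e_1$, Theorem \ref{thm.orbit} becomes
$$\frac{J_K(\lambda;h)}{\dim V_\lambda}=\exp\sum_{l=1}^Nh^{l-1}S_l(h\lambda)+O(e^{-c/|h|}).$$
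So for every simple Lie algebra the Melvin--Morton--Rozansky expansion is an asymptotic expansion, and its truncation at $N$ loops has an exponentially small error. For $sl_2$ the asymptotic expansion is due to Garoufalidis and L\^e \cite{GL2}.
\end{rem}

\end{document}
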